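# The vanishing conjecture for reductive groups in every characteristic, and Lysenko's construction of automorphic sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Frenkel–Gaitsgory–Vilonen vanishing conjecture for ℓ-adic sheaves on $\mathrm{Bun}_G$, for every reductive group, every representation of the dual group and every characteristic, with the optimal bound. In particular, Lysenko's vanishing conjecture for Levi subgroups holds, and his cuspidality theorem becomes unconditional. Outside finitely many characteristics for each root datum, we also prove his conjectural construction of Hecke eigensheaves, in a stronger form.

## 1. Introduction

### 1.1. Averaging functors

Let $k$ be algebraically closed of characteristic $p>0$. Let $X/k$ be a smooth projective connected curve of genus $g$, and $G/k$ a connected reductive group. Put $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and $\mathrm{Bun}=\mathrm{Bun}_G$. We write $D(-)$ for the category of $\Lambda$-complexes that are bounded and constructible on quasi-compact open substacks. Tate twists are omitted.

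Let $V\neq0$ be a finite-dimensional representation of $\check G$, and $W\neq 0$ a local system on $X$. Let $\mathcal H_d$ be the Hecke stack of modifications at $d$ ordered points, with projections $\mathfrak p,\mathfrak q$ to $\mathrm{Bun}$. Geometric Satake [MV] gives an $S_d$-equivariant complex $\mathcal S_V^{(d)}$ on $\mathcal H_d$, perverse on the fibres over $\mathrm{Bun}\times X^d$. As usual, signs are chosen so that $S_d$ acts on its fibre cohomology $V^{\otimes d}$ by ordinary permutations.

Put $\mathcal L=\mathcal S_V^{(d)}\otimes W^{\boxtimes d}$. For a partition $\tau=(\tau_1\ge\tau_2\ge\cdots)$ of $d\ge1$, viewed as a representation of $S_d$, define
$$\mathrm{Av}^\tau_{V,W}(A)=\mathrm{Hom}_{S_d}\big(\tau,\ \mathfrak q_!(\mathfrak p^*A\otimes\mathcal L)\big)[d].$$
For $\tau=(d)$ we write $\mathrm{Av}^d_{V,W}$. This is the functor defined by Laumon's sheaf.

For a complex $C$, put $\mathbb S_\tau C=\mathrm{Hom}_{S_d}(\tau,C^{\otimes d})$. We orient $\mathcal H_d$ so that $\mathrm{Av}^\tau_{V,W}$ multiplies an $E$-Hecke eigensheaf by $(\mathbb S_\tau R\Gamma(X,W\otimes V_E))[d]$.

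### 1.2. Previous results

- For $G=\mathrm{GL}_n$, $V$ standard and $W$ irreducible of rank greater than $n$, Frenkel, Gaitsgory and Vilonen [FGV] conjectured that $\mathrm{Av}^d_{V,W}=0$ for $d>(2g-2)n\operatorname{rk}W$. The case $n=1$ is due to Deligne. Gaitsgory [G1] proved the conjecture.
- Lysenko [Lys] generalized Laumon's theorem on parabolic restriction of Laumon's sheaf. He deduced a cuspidality theorem (his Corollary 4), conditional on a vanishing conjecture for Levi subgroups (Conjecture 4), which he noted holds for $\mathrm{GL}_n$ and $\mathrm{GSp}_4$. He also proposed a construction of eigensheaves (Conjecture 1).
- In characteristic zero, vanishing for all $G$ follows from the spectral action of Drinfeld and Gaitsgory [G2].
- In characteristic $p$, the spectral action of [AGKRRV] is defined only on the subcategory $\mathrm{Shv}_{\mathrm{Nilp}}$ of sheaves with nilpotent singular support. Under restrictions on $p$, Gaitsgory and Raskin [GR] proved the Langlands equivalence for this subcategory up to possibly missing spectral components. The preprint [OAI] shows that no component is missing.

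The vanishing conjecture concerns all sheaves, and Lysenko's construction starts from a sheaf that is in general outside $\mathrm{Shv}_{\mathrm{Nilp}}$. To my knowledge, neither of his two conjectures was previously proved for general $G$, even for large $p$.

### 1.3. Vanishing theorems

Lifting $X$ to characteristic zero (§2) gives a complex curve $X_{\mathbb C}$. Its topological fundamental group $\Gamma$ maps to $\pi_1(X)$ with dense image. Below, $\sigma$ ranges over all homomorphisms $\Gamma\to\check G(\Lambda)$. The next three statements hold for **every** $p$.

**Theorem 1.** *If $\mathbb S_\tau R\Gamma(X_{\mathbb C},W\otimes V_\sigma)=0$ for every $\sigma$, then $\mathrm{Av}^\tau_{V,W}$ vanishes on all of $D(\mathrm{Bun})$.*

**Theorem 2.** *Put $m=\operatorname{rk}W\cdot\dim V$.*

*(a) Suppose that no irreducible constituent of $W^*$ is a constituent of any $V_\sigma$. This holds, for example, if $W$ is irreducible and its rank exceeds the dimension of each irreducible summand of $V$. Then*
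$$\mathrm{Av}^\tau_{V,W}=0\iff \tau_1>(2g-2)m .$$
*In particular, $\mathrm{Av}^d_{V,W}=0$ exactly when $d>(2g-2)m$.*

*(b) For arbitrary $V$ and $W$, we have $\mathrm{Av}^\tau_{V,W}=0$ whenever $\tau_{2m+1}>2gm$.*

Now let $\gamma$ be a *1-admissible datum* in the sense of [Lys]. This means that $Z(G)\cong\mathbb G_m$, that $\gamma$ is a minuscule dominant coweight generating $\pi_1(G)\cong\mathbb Z$, and that $V^\gamma$ is faithful. Put $r=\dim V^\gamma$. Lysenko's functor $\mathrm{Av}^d_W$ is our $\mathrm{Av}^d_{(V^\gamma)^*,W}$.

**Corollary 3.** *Conjecture 4 of [Lys] holds with the optimal constant $c(P)=(2g-2)r^2$. That is, for every proper Levi subgroup $M$ and every irreducible $W$ of rank $r$, Lysenko's functors $\mathrm{Av}^\mu_W$ on $D(\mathrm{Bun}_M)$ vanish when $\mu$ has degree $d>(2g-2)r^2$.*

*Consequently, for such $W$ and $d$, the complex $\mathrm{Av}^d_W(A)$ is cuspidal for every $A\in D(\mathrm{Bun})$. Every $E$-Hecke eigensheaf with $V^\gamma_E$ irreducible is cuspidal.*

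### 1.4. The construction of eigensheaves

Keep $\gamma$ as above and put $d_G=\dim\mathrm{Bun}$. In the notation of [Lys], let $\mathrm{Poinc}=\pi_!\mathcal P^0_\psi$. This is the $!$-direct image of $\mathrm{ev}^*\mathcal L_\psi[\dim \mathrm{Bun}_N^{\mathcal F_T}]$ under $\mathrm{Bun}_N^{\mathcal F_T}\to\mathrm{Bun}$. Lysenko's complex on the component $\mathrm{Bun}^d$ is
$$\mathcal A^d_W=\pi_!\mathcal P^d_{W,\psi}=\mathrm{Av}^d_W(\mathrm{Poinc}).$$
An eigensheaf $K$ is *generic normalized* if $R\Gamma_c(\mathrm{Bun},\mathrm{Poinc}\otimes K)\cong\Lambda[d_G]$.

The following hypothesis, taken from [OAI], excludes finitely many primes for a given root datum.

**(H)** The prime $p$ is very good and does not divide the order of the Weyl group, and:

1. $\mathfrak g$ has a nondegenerate invariant symmetric form that is nondegenerate on the centre of every Levi subalgebra;
2. Chevalley restriction is an isomorphism for every Levi subgroup;
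3. the scheme-theoretic centralizer of every semisimple element of $\mathfrak g$ is a Levi subgroup;
4. over every extension field of $k$, every nilpotent element of $\mathfrak g$ lies in the Lie algebra of the unipotent radical of a rational parabolic.

**Theorem 4.** *Assume (H). Let $W$ be irreducible of rank $r$, and let $\Sigma$ be the set of isomorphism classes of $\check G$-local systems $E$ with $V^\gamma_E\cong W$. Then $\Sigma$ is finite. For each $E\in\Sigma$ there is a perverse $E$-Hecke eigensheaf $K_E$, irreducible on every component, with $K_E$ and $\mathbb DK_E$ generic normalized. For every positive $d>(2g-2)r^2$:*

*(a) Every perverse cohomology sheaf of $\mathcal A^d_W$ is a finite iterated extension of the sheaves $K_E|_{\mathrm{Bun}^d}$, $E\in\Sigma$.*

*(b) The complex $\mathcal A^d_W$ lies in perverse degrees $\le d-d_G$, and*
$${}^p\mathcal H^{d-d_G}(\mathcal A^d_W)\cong\bigoplus_{E\in\Sigma}K_E|_{\mathrm{Bun}^d}.$$

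*(c) Lysenko's morphism $\mathcal A^d_W\to K_E[d_G-d]$, numbered (3) in [Lys], induces a nonzero multiple of the projection onto the summand indexed by $E$.*

Lysenko's condition (A) says that $\Sigma$ is a single point. Thus **his Conjecture 1 holds under (H), with his unspecified open substack $U_d$ equal to all of $\mathrm{Bun}^d$ and with an explicit bound on $d$.**

Theorem 4 uses the existence results of [GLC], [GR] and [OAI]. Its new content is (a)–(c), and I do not prove it for the primes excluded by (H). Theorems 1 and 2 and Corollary 3 use none of those three works.

**Method.** A sheaf on $\mathrm{Bun}$ need not lift to characteristic zero, so we lift the kernel of the functor instead. This requires local acyclicity of the diagonal kernel. That statement, and the use of nearby cycles in this setting, are due to Gaitsgory and Raskin [GR]. Since their paper has standing assumptions on $p$, §3 gives a different proof that works for all $p$. It combines Drinfeld's idea of compactifying the diagonal by the Vinberg monoid with stable maps, which Campbell [Cam] used for $\mathrm{Bun}_B$.

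## 2. Nearby cycles and Hecke functors

Let $R$ be the ring of Witt vectors of $k$, with closed point $s$ and geometric generic point $\eta$. Lift $X$ to a smooth projective curve over $R$ and $G$ to a split reductive group, keeping the same letters. Local systems on $X$ extend uniquely over $R$.

The algebraically closed field of $\eta$ contains $\mathbb Q_p$, so $X_\eta$ descends to a subfield isomorphic to $\mathbb C$. This defines $X_{\mathbb C}$. Specialization of fundamental groups is surjective, so $\Gamma\to\pi_1(X_s)$ has dense image. Our constructions commute with extension of algebraically closed ground fields, so assertions over $\eta$ may be proved over $\mathbb C$.

Fix $\Lambda\cong\mathbb C$. By comparison [BBD, §6.1] and Riemann–Hilbert, we regard ℓ-adic complexes over $\mathbb C$ as complexes of D-modules. This functor is conservative, t-exact, compatible with the six operations, and fully faithful on perverse sheaves.

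For a stack $\mathcal Y$ locally of finite type over $R$, let $\Psi:D(\mathcal Y_\eta)\to D(\mathcal Y_s)$ be the nearby cycles functor. It is perverse t-exact. It commutes with duality, smooth pullback, proper pushforward, external products, and tensoring with local systems on $\mathcal Y$ [Ill, §4; HS].

Call a complex $A$ on $\mathcal Y$ *acyclic* if $A_s\to\Psi(A_\eta)$ is an isomorphism. This property is local in the smooth topology and preserved by proper pushforward. It can be checked after pushforward along a closed immersion. We allow proper morphisms $f$ with finite diagonal: with our coefficients, $f_!=f_*$ and proper base change holds for them [Ols].

**Lemma 5.** *Let $u$ be a morphism from a split torus over $R$ to $\mathbb A^n_R$ whose coordinates are characters. Then $u_!\Lambda$ is acyclic.*

*Proof.* In the real cocharacter space of the torus, take the preimage of the positive orthant and subdivide it into a regular fan. This factors $u$ as an open immersion $j$ into a smooth toric $R$-scheme, followed by a proper map. The sheaf $j_!\Lambda$ has a finite resolution by sums of constant sheaves on closed toric strata. These strata are smooth over $R$, so $j_!\Lambda$ is acyclic. ∎

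**Proposition 6.** *Let $\mathcal Y$ be a smooth stack over $R$, and let $\mathrm{Av}^\tau_{V,W}$ act on sheaves on $\mathcal Y\times\mathrm{Bun}$ through the second factor. Then $\mathrm{Av}^\tau_{V,W}\circ\Psi\cong\Psi\circ\mathrm{Av}^\tau_{V,W}$.*

*Proof.* This is the usual Bott–Samelson argument, also used in [GR]. For each highest weight $\lambda$ of $V$, take a Bott–Samelson variety mapping onto the Schubert variety $\overline{\mathrm{Gr}}{}^\lambda$. Include an additional first factor $G/B$, so that it is equivariant for $G[[t]]$ as well as for coordinate changes. It is smooth and projective over $R$.

Twist the disjoint union of these varieties over $\mathrm{Bun}\times X$ and iterate $d$ times. We obtain a proper representable map $b:\mathcal B\to\mathcal H_d$ such that $\mathfrak pb$ is smooth. Recall that $\mathcal S_V^{(d)}$ is the direct image under convolution of the twisted product of $d$ copies of $\mathcal S_V^{(1)}$. By the equivariant decomposition theorem, $\mathcal L_\eta$ is therefore a direct summand of a sum of shifts of $b_*W^{\boxtimes d}$.

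For $A\in D((\mathcal Y\times\mathrm{Bun})_\eta)$, consider the natural map
$$\mathfrak p^*\Psi A\otimes\Psi L\longrightarrow\Psi(\mathfrak p^*A\otimes L).$$
It is an isomorphism for $L=b_*W^{\boxtimes d}$, by the projection formula and proper and smooth base change. It is functorial in $L$, so it is an $S_d$-equivariant isomorphism for $L=\mathcal L_\eta$.

Next we identify $\Psi\mathcal L_\eta$. On the affine Grassmannian, $\Psi(\mathrm{IC}_\lambda)$ is perverse. It is a shifted summand of a Bott–Samelson direct image, hence a direct sum of sheaves $\mathrm{IC}_\mu$. It contains $\mathrm{IC}_\lambda$, because the open orbit is smooth over $R$. By properness, its total cohomology has dimension $\dim V^\lambda$. Every $\mathrm{IC}_\mu$ has nonzero cohomology, so $\Psi(\mathrm{IC}_\lambda)=\mathrm{IC}_\lambda$.

The Künneth formula and proper base change now give $\Psi\mathcal L_\eta\cong\mathcal L_s$. Over the locus of distinct points this is the Künneth isomorphism, so it is $S_d$-equivariant there. Up to shift, both sides are middle extensions from that locus, so it is equivariant everywhere.

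Finally, apply $\mathfrak q_!$, which is proper on the support, and take the $\tau$-part. ∎

## 3. The diagonal

**Proposition 7.** *Let $\Delta:\mathrm{Bun}\to\mathrm{Bun}\times_R\mathrm{Bun}$ be the diagonal. For every $p$ and every $G$, the complex $\Delta_!\Lambda$ is acyclic.*

*Proof.* **Step 1: the Vinberg model.** Let $T$ be a split maximal torus with simple roots $\alpha_i$, $i\in I$, and let $U,U^-$ be the corresponding unipotent subgroups. Let $\overline G$ be the wonderful compactification of $G_{\rm ad}$ over $R$ [Li]. It is a smooth projective $G\times G$-scheme, covered by translates of the big cell $U^-\times\mathbb A^I\times U$. In this cell, $h\in T$ has coordinates $(\alpha_i(h)^{-1})$.

Choose a basis $(\lambda_j)$ of $X^*(T)$ consisting of dominant weights, with Weyl modules $\mathcal V_j$. Let $t\in\mathbb A^I$ act on the weight space $\lambda_j-\sum n_i\alpha_i$ by $\prod t_i^{n_i}$. The formula $(u^-,t,u)\mapsto u^-tu$ gives a nowhere zero endomorphism of $\mathcal V_j$. So the map $G_{\rm ad}\to\mathbb P(\mathrm{End}\,\mathcal V_j)$ extends to the big cell and, by equivariance, to $\overline G$.

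Pulling back the tautological $\mathbb G_m$-torsors gives a $G\times G$-equivariant $T$-torsor $\widetilde G\to\overline G$. Over $G_{\rm ad}$ it is $(G\times T)/Z(G)$. Over the big cell it is trivialized by the formula above.

In this trivialization, the map $(x,z)\mapsto(\alpha_i(z))$ on $(G\times T)/Z(G)$ becomes
$$(u^-,t,u,z)\longmapsto(t_i\alpha_i(z)).$$
It therefore extends to a $G\times G$-invariant, $T$-equivariant map $a:\widetilde G\to\mathbb A^I$, with $a^{-1}(1,\dots,1)=G$.

The section $t\mapsto(1,t,1,1)$ of $a$ has an orbit map $G\times G\times\mathbb A^I\to\widetilde G$. This restricts to an isomorphism from $U^-T\times U\times\mathbb A^I$ onto the preimage of the big cell. By equivariance, the orbit map is smooth and surjective. Hence
$$[\overline G/G\times G]=[\widetilde G/G\times G\times T]\longrightarrow[\mathbb A^I/T]\tag{1}$$
is a gerbe with smooth relative inertia.

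**Step 2: stable maps.** Let $\mathfrak X$ be the stack of prestable curves $C$ of genus $g$ with a degree one map $\pi:C\to X$. Each geometric fibre is $X$ with trees of rational curves attached, and $R\pi_*\mathcal O=\mathcal O$.

Let $\mathfrak M$ classify a point of $\mathfrak X$, a $T$-torsor $\mathcal T$ on $C$ of total degree zero, and sections $s_i$ of the line bundles $\alpha_i(\mathcal T)$. The pair $(\mathcal T,(s_i))$ is a map $C\to[\mathbb A^I/T]$. Let $\iota:\operatorname{Spec}R\to\mathfrak M$ be the point with $C=X$, $\mathcal T$ trivial and all $s_i=1$.

Let $\mathcal Z$ classify a pair $F,F'\in\mathrm{Bun}$ and a genus $g$ stable map from $C$ to the twisted bundle $\overline G_{F,F'}\to X$. We require that $C$ have degree one over $X$, and that the $T$-torsor pulled back from $\widetilde G$ have total degree zero.

An equivariant ample line bundle on $\overline G$ is associated with $\widetilde G$, so these conditions fix the degree of the stable map. By [AO, §2], the projection $f:\mathcal Z\to\mathrm{Bun}\times\mathrm{Bun}$ is proper with finite diagonal.

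Composition with (1) defines $\phi:\mathcal Z\to\mathfrak M$. We check that $\phi$ is smooth by the infinitesimal criterion. Suppose that $C$, $\pi$ and the map to $[\mathbb A^I/T]$ have been lifted across a small extension of Artin rings. The obstruction to lifting the map to the gerbe (1) lies in $H^2$ of a vector bundle on a curve, so it vanishes. The resulting $G\times G$-torsor on the lifted curve is still pulled back from $X$. Indeed, $R\pi_*\mathcal O=\mathcal O$ identifies the deformations of a torsor on $X$ with those of its pullback. Stability is unaffected, so $\phi$ is smooth.

Since $a^{-1}(1,\dots,1)=G$, the fibre of $\phi$ over $\iota$ classifies $F,F'$ together with an isomorphism between them. This fibre is $\mathrm{Bun}$, mapping to $\mathrm{Bun}\times\mathrm{Bun}$ by $\Delta$. Base change gives
$$\Delta_!\Lambda=f_!\,\phi^*\iota_!\Lambda .$$
It remains to prove that $\iota_!\Lambda$ is acyclic.

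**Step 3: a local description of $\iota$.** Fix a $k$-point of $\mathfrak M$, with curve $C_0$ and torsor $\mathcal T_0$. The Fulton–MacPherson spaces $X[n]$, which classify stable $n$-pointed degree one maps to $X$, form a smooth cover of $\mathfrak X$ [FM]. They provide a smooth chart $S\to\mathfrak X$ around $C_0$ with the following properties.

- There are functions $t_e$, indexed by the set $J$ of nodes of $C_0$, defining a smooth map $S\to\mathbb A^J_R$.
- Near the node $e$, the universal curve $C$ has the equation $xy=t_e$.
- The open locus where $C=X$ is $S^\circ=\{\prod t_e\neq0\}$.

Over $\{t_e=0\}$, the node $e$ cuts off a rational tree. These trees form a Cartier divisor $Y_e\subset C$. On $C_0$, the bundle $\mathcal O(Y_e)$ has degrees $1$ and $-1$ on the two components adjacent to $e$, and degree zero on the others.

The dual graph of $C_0$ is a tree and $\mathcal T_0$ has total degree zero. Hence there are cocharacters $\nu_e$ such that $\mathcal T_\nu=\mathcal O(\sum_e\nu_eY_e)$ has the same multidegree on $C_0$ as $\mathcal T_0$.

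Let $\mathcal U\subset\mathfrak M\times_{\mathfrak X}S$ be the open substack where $\mathcal T\otimes\mathcal T_\nu^{-1}$ has degree zero on all components of the fibres. It contains our point. On $\mathcal U$ this torsor descends uniquely to $X$.

The condition that the descended torsor be pulled back from the base is closed, because the Picard scheme of $X$ is separated. The resulting closed substack of $\mathcal U$ is $[\mathcal N/T]$, where $\mathcal N\to S$ is the scheme of tuples of sections of the line bundles $\alpha_i(\mathcal T_\nu)$.

The base change of $\iota$ to $S$ has source $S^\circ$. It factors through $[\mathcal N/T]$, because $\mathcal T_\nu$ is canonically trivial over $S^\circ$. Its pullback to $\mathcal N$ is
$$u:S^\circ\times T\to\mathcal N,\qquad (y,z)\mapsto\big(y,(\alpha_i(z)\cdot 1)_i\big).$$
So it suffices to show that $u_!\Lambda$ is acyclic.

**Step 4: reduction to a monomial map.** After an étale localization of $S$, choose finitely many sections $c$ of $C\to S$ through the smooth locus. Choose enough of them on each component that sections of each $\alpha_i(\mathcal T_\nu)|_{C_0}$ are determined by their values at the points $c$.

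The scheme $\mathcal N$ has the form $\operatorname{Spec}\operatorname{Sym}\mathcal F$ for a coherent sheaf $\mathcal F$ on $S$. By Nakayama's lemma, after shrinking $S$, evaluation at the sections $c$ is a closed immersion of $\mathcal N$ into a vector bundle.

Write $e<c$ if $c$ meets the tree cut off by $e$ in $C_0$. After shrinking again, $c^*Y_e$ is the divisor $\{t_e=0\}$ if $e<c$, and is empty otherwise. The $t_e$ therefore trivialize this vector bundle. In that trivialization, the fibre coordinates of $u$ are
$$\alpha_i(z)\prod_{e<c}t_e^{\langle\alpha_i,\nu_e\rangle}.$$

Thus $u$ followed by the closed immersion is the base change, along the smooth map $S\to\mathbb A^J$, of a monomial map $\mathbb G_m^J\times T\to\mathbb A^J\times\mathbb A^n$. Lemma 5 finishes the proof. ∎

## 4. Proof of the vanishing theorems

Let $\mathrm{LS}$ be the derived stack of de Rham $\check G$-local systems on $X_{\mathbb C}$. Its $\mathbb C$-points are the homomorphisms $\sigma$ up to conjugacy. We use the following theorem of Drinfeld and Gaitsgory [G2, §4.5, Corollary 4.5.5].

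> The Hecke action of $\mathrm{Rep}(\check G)_{\rm Ran}$ on the category of all D-modules on $\mathrm{Bun}_{\mathbb C}$ factors through the symmetric monoidal localization functor $\mathrm{Rep}(\check G)_{\rm Ran}\to\mathrm{QCoh}(\mathrm{LS})$.

Write $\star$ for the resulting action of $\mathrm{QCoh}(\mathrm{LS})$. Let $\mathcal E_{V,W}$ be the perfect complex on $\mathrm{LS}$ with fibres $R\Gamma(X_{\mathbb C},W\otimes V_\sigma)$. Localization sends the object $V^{\boxtimes d}\otimes W^{\boxtimes d}$ over $X^d$ to $\mathcal E_{V,W}^{\otimes d}$, compatibly with permutations. Hence, over $\mathbb C$,
$$\mathrm{Av}^\tau_{V,W}(A)\cong(\mathbb S_\tau\mathcal E_{V,W})\star A\,[d].\tag{2}$$

**Proof of Theorem 1.** Over each geometric point of $\operatorname{Spec}R$, consider the kernel
$$\mathcal K=\mathrm{Hom}_{S_d}\big(\tau,(\mathfrak p,\mathfrak q)_!\mathcal L\big)[d]\in D(\mathrm{Bun}\times\mathrm{Bun}).$$
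For points $y,y'$ of $\mathrm{Bun}$, base change and the projection formula give
$$\mathcal K_{(y,y')}=\mathrm{Av}^\tau_{V,W}(y_!\Lambda)_{y'},\qquad \mathrm{Av}^\tau_{V,W}(A)_{y'}=R\Gamma_c\big(\mathrm{Bun},A\otimes\mathcal K|_{\mathrm{Bun}\times y'}\big).$$
So the functor vanishes if and only if $\mathcal K$ does.

By hypothesis, the perfect complex $\mathbb S_\tau\mathcal E_{V,W}$ has zero fibre at every $\mathbb C$-point, so it is zero. By (2), the functor vanishes over $\mathbb C$. Hence $\mathcal K_\eta=0$.

Finally, $\mathcal K$ is obtained by applying $\mathrm{Av}^\tau_{V,W}$ in the second variable to $\Delta_!\Lambda$. Propositions 6 and 7 give $\mathcal K_s\cong\Psi(\mathcal K_\eta)=0$. ∎

**Proof of Theorem 2.** Suppose that a complex of vector spaces has total even cohomology of dimension $a$ and total odd cohomology of dimension $b$. Then $\mathbb S_\tau$ kills it exactly when $\tau_{a+1}>b$ [Del, 1.9].

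For $R\Gamma(X_{\mathbb C},W\otimes V_\sigma)$, we have $a=h^0+h^2\le2m$ and $b=a+(2g-2)m\le2gm$. Theorem 1 gives (b).

Under the hypothesis of (a), both $H^0=\mathrm{Hom}(W^*,V_\sigma)$ and $H^2=\mathrm{Hom}(V_\sigma,W^*)^*$ vanish. So $a=0$, and Theorem 1 gives vanishing for $\tau_1>(2g-2)m$. The stated example satisfies the hypothesis because an irreducible $W$ remains irreducible on $\Gamma$.

For the converse, apply the functor to the constant sheaf, directly over $k$. Taking $\sigma$ trivial shows that $W$ has no trivial constituent. So $R\Gamma(X,W)$ is concentrated in degree one, where it has dimension $(2g-2)\operatorname{rk}W$.

The direct image of $\mathcal S_V^{(d)}$ from a fibre of $\mathfrak q$ to $X^d$ has constant cohomology sheaves, with total fibre $V^{\otimes d}$ [MV, §6]. The Leray spectral sequence degenerates, because $W^{\boxtimes d}$ has cohomology only in degree $d$. The total cohomology of a stalk of $\mathfrak q_!\mathcal L$ is therefore the $S_d$-module
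$$(H^1(X,W)\otimes V)^{\otimes d}\otimes\mathrm{sgn}.$$
By Schur–Weyl duality, it contains $\tau$ whenever $\tau_1\le(2g-2)m$. ∎

**Proof of Corollary 3.** The restriction $V^\gamma|_{\check M}$ is the sum of the minuscule modules $U^\lambda$, where $\lambda$ runs through the $M$-dominant Weyl conjugates of $\gamma$. Lysenko describes $\mathcal L^\mu_W$ by symmetric-group invariants in convolutions of the corresponding sheaves [Lys, §4.5]. That description says that, as functors on $D(\mathrm{Bun}_M)$,
$$\bigoplus_{\deg\mu=d}\mathrm{Av}^\mu_W=\mathrm{Av}^d_{V,W},\qquad V=(V^\gamma)^*|_{\check M}.$$

Since $M$ is proper, $Z(\check M)$ has dimension at least two. It acts faithfully on $V$, so it cannot act by scalars. Hence every irreducible summand of $V$ has dimension less than $r=\operatorname{rk}W$.

By Theorem 2(a) for the group $M$, the displayed sum vanishes exactly when $d>(2g-2)r^2$. The cuspidality assertions are [Lys, Corollary 4], whose hypothesis is now proved. ∎

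## 5. Proof of Theorem 4

Write $V=V^\gamma$. If $V_\sigma\cong W$, then faithfulness of $V$ shows that $\sigma$ extends continuously to $\pi_1(X)$. So $\Sigma$ is also the set of $\mathbb C$-points $\sigma$ of $\mathrm{LS}$ with $V_\sigma\cong W$.

Such a $\sigma$ is irreducible. Indeed, if it factored through a proper parabolic, the invariants of the unipotent radical would give a proper nonzero subsystem of $V_\sigma$. By Schur's lemma, $\mathrm{Aut}(\sigma)=Z(\check G)=\mathbb G_m$, the group of scalars of $V$.

### 5.1. Quoted results

By [Lys, Remark 1], changing $\mathcal F_T$ amounts to translating $\mathrm{Bun}$ by a $Z(G)$-torsor, which commutes with Hecke functors. We may therefore take $\mathcal F_T=\rho(\Omega)$.

Then $\mathrm{Poinc}$ is, up to shift, the vacuum Poincaré object of [GLC, I] and [GR, §1.1]. This object is also defined as an ℓ-adic complex in characteristic zero, compatibly with Riemann–Hilbert [GLC, I, §3.3]. We use Lysenko's shift throughout.

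**(Q1)** The functor $\Phi(\mathcal F)=\mathcal F\star\mathrm{Poinc}$, from $\mathrm{QCoh}(\mathrm{LS})$ to D-modules on $\mathrm{Bun}_{\mathbb C}$, is fully faithful. The geometric Langlands equivalence [GLC] identifies it, up to shift, with the embedding $\mathrm{QCoh}\hookrightarrow\mathrm{IndCoh}_{\rm Nilp}$.

**(Q2)** Over $\mathbb C$, the functor $R\mathrm{Hom}(\mathrm{Poinc},-)[d_G]$ is t-exact on $\mathrm{Shv}_{\rm Nilp}$ and commutes with duality on constructible objects [FR, Theorem D]. Let $\sigma:\operatorname{Spec}\mathbb C\to\mathrm{LS}$ be irreducible with automorphism group $Z(\check G)$. Then
$$K_{\sigma,\mathbb C}=\Phi(\sigma_*\mathbb C)[-d_G]$$
is a perverse, regular holonomic Hecke eigensheaf with nilpotent singular support. It is irreducible on every component [FR, Theorem 11.1.4.1; GLC, I, Theorem 6.1.3].

**(Q3)** Assume (H). Then $\Psi(\mathrm{Poinc}_\eta)=\mathrm{Poinc}_s$, and $\Psi$ preserves eigensheaves whose eigenvalue extends over $R$ [GR].

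For an irreducible $\check G$-local system $E$ on $X$, let $Z$ be its component in the stack of restricted local systems. Let $\mathcal C_{E,\eta}$ and $\mathcal C_{E,s}$ be the corresponding direct factors of $\mathrm{Shv}_{\rm Nilp}$ on the two fibres. They contain the $E$-eigensheaves. Then $\Psi:\mathcal C_{E,\eta}\to\mathcal C_{E,s}$ is an equivalence commuting with $R\mathrm{Hom}(\mathrm{Poinc},-)$.

The last assertion combines the cited results as follows. Since $E$ is irreducible, $\mathrm{IndCoh}_{\rm Nilp}(Z)=\mathrm{QCoh}(Z)$. By [GR, Theorem 1.3.9] and the full support theorem of [OAI], acting on the projection of $\mathrm{Poinc}$ gives an equivalence from $\mathrm{QCoh}(Z)$ to each of the two categories. Both equivalences identify $R\mathrm{Hom}(\mathrm{Poinc},-)$ with $\Gamma_!(Z,-)$ [GR, §1.2]. The functor $\Psi$ intertwines them, because it is $\mathrm{QCoh}(Z)$-linear and preserves the projected Poincaré object [GR, Theorem 3.1.6].

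### 5.2. The spectral computation

Put $\mathcal E=\mathcal E_{V^*,W}$, a perfect complex of amplitude $[0,2]$. For $\sigma\in\Sigma$ and $n\in\mathbb Z$, let $\delta_{\sigma,n}$ be the direct image of the weight $n$ line bundle on the residual gerbe $B\mathbb G_m$ of $\sigma$.

**Lemma 8.** *The set $\Sigma$ is a finite set of closed points. Let $d>(2g-2)r^2$ be positive. Then $\mathrm{Sym}^d\mathcal E$ is bounded and lies in degrees $\le2d$. Its cohomology sheaves are finite iterated extensions of sheaves $\delta_{\sigma,n}$, and*
$$\mathcal H^{2d}(\mathrm{Sym}^d\mathcal E)\cong\bigoplus_{\sigma\in\Sigma}\delta_{\sigma,n_\sigma}$$
*for some integers $n_\sigma$.*

*Proof.* Let $\mathcal Q=\mathcal H^2(\mathcal E)$, a coherent sheaf on the classical truncation of $\mathrm{LS}$. Its fibre at $\sigma$ is $\mathrm{Hom}(W,V_\sigma)^*$. This has dimension one on $\Sigma$ and is zero elsewhere. Thus $\mathcal Q$ is locally cyclic, and $\mathbb P(\mathcal Q)=\operatorname{Proj}\operatorname{Sym}\mathcal Q$ is a closed substack of $\mathrm{LS}$ on which $\mathcal Q$ is a line bundle.

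We determine its scheme structure. By Poincaré duality in families, a line bundle quotient $\mathcal Q\to L$ is the same as a horizontal map $W\to V_\sigma\otimes L$ that is nonzero at every geometric point of the base. Such a map is an isomorphism, because $W$ is irreducible of rank $r$. Hence $\mathbb P(\mathcal Q)=[Y/\mathbb G_m]$, where $Y$ is the classical fibre of $\mathrm{LS}_{\check G}\to\mathrm{LS}_{\mathrm{GL}(V)}$ over $W$.

The scheme $Y$ classifies horizontal reductions of $W$ to $\check G$. Evaluation at a point of the curve embeds it as a closed subscheme of $\mathrm{GL}(V)/\check G$, so it is of finite type. Its tangent space at $\sigma$ is $H^0(X_{\mathbb C},(\mathrm{End}V/\check{\mathfrak g})_\sigma)$.

Since $\check{\mathfrak g}$ is a $\check G$-direct summand of $\mathrm{End}V$, this tangent space is the cokernel of
$$H^0(X_{\mathbb C},\check{\mathfrak g}_\sigma)\longrightarrow \mathrm{End}(W)=\mathbb C.$$
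The cokernel vanishes, because $\check{\mathfrak g}$ contains the scalars. So $Y$ is finite and reduced. Therefore $\Sigma$ is finite, and $\mathbb P(\mathcal Q)$ is the disjoint union of the residual gerbes of its points.

The top degree of $\mathcal E$ is even, so right exactness of tensor products gives
$$\mathcal H^{2d}(\mathrm{Sym}^d\mathcal E)=\mathrm{Sym}^d\mathcal Q.$$
This is a line bundle on that union of gerbes, which proves the displayed formula.

Outside $\Sigma$, the complex $\mathcal E$ is a vector bundle of rank $(2g-2)r^2$ placed in degree one. So $\mathrm{Sym}^d\mathcal E$ vanishes there. Since $\mathrm{LS}$ is quasi-smooth, this perfect complex has bounded coherent cohomology. Its cohomology sheaves are supported on $\Sigma$, so they have finite filtrations of the stated kind. ∎

### 5.3. Characteristic zero

We have $\sigma_*\mathbb C=\bigoplus_n\delta_{\sigma,n}$. By (Q1), $\Phi(\delta_{\sigma,n})[-d_G]$ is a nonzero indecomposable direct summand of $K_{\sigma,\mathbb C}$. By (Q2), it is therefore the restriction of $K_{\sigma,\mathbb C}$ to one component. In particular, $\Phi[-d_G]$ sends every finite iterated extension of the $\delta_{\sigma,n}$ to a perverse sheaf.

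By (2), $\mathcal A^d_W=\Phi(\mathrm{Sym}^d\mathcal E)[d]$. Applying $\Phi$ to the finite truncation filtration gives
$${}^p\mathcal H^{\,j-d-d_G}(\mathcal A^d_W)=\Phi\big(\mathcal H^j(\mathrm{Sym}^d\mathcal E)\big)[-d_G].$$
The complex $\mathcal A^d_W$ lives on $\mathrm{Bun}^d$, so only that component occurs. Lemma 8 now gives (a) and (b) for D-modules.

These statements also hold ℓ-adically. For large $d$, the sheaf $K_{\sigma,\mathbb C}|_{\mathrm{Bun}^d}$ is a direct summand of an ℓ-adic perverse sheaf by (b), so it is ℓ-adic. On any other component, $K_{\sigma,\mathbb C}$ is a summand of an iterated Hecke transform of such a sheaf, so it is ℓ-adic too. The eigen-isomorphisms and the filtrations in (a) are ℓ-adic by full faithfulness.

We thus obtain eigensheaves $K_{E,\eta}$ over $\eta$, for $E\in\Sigma$, satisfying (a) and (b). By (Q1) and the duality statement in (Q2),
$$R\mathrm{Hom}(\mathrm{Poinc},K_{E,\eta})\cong R\mathrm{Hom}(\mathrm{Poinc},\mathbb DK_{E,\eta})\cong\Lambda[-d_G].\tag{3}$$

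### 5.4. Characteristic $p$

Put $K_E=\Psi(K_{E,\eta})$, a perverse $E$-Hecke eigensheaf. Proposition 6 and (Q3) give $\Psi(\mathcal A^d_{W,\eta})=\mathcal A^d_{W,s}$. Since $\Psi$ is t-exact, (a) and (b) follow.

By (Q3), $\Psi$ is a t-exact equivalence onto $\mathcal C_{E,s}$, so it preserves simple objects of the hearts. The heart of $\mathcal C_{E,s}$ is closed under perverse subobjects, because nilpotent singular support passes to subobjects and $\mathcal C_{E,s}$ is a direct factor. Hence $K_E$ is nonzero and irreducible on every component. For different $E$ these restrictions are not isomorphic, since they lie in different factors.

The dual $\mathbb DK_{E,\eta}$ is an eigensheaf for the irreducible local system $E^*$. Applying (Q3) to $E$ and $E^*$ shows that (3) also holds for $K_E$. The complex $R\Gamma_c(\mathrm{Bun},\mathrm{Poinc}\otimes K)$ is dual to $R\mathrm{Hom}(\mathrm{Poinc},\mathbb DK)$. So both $K_E$ and $\mathbb DK_E$ are generic normalized.

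It remains to prove (c), and for this it suffices to show that Lysenko's morphism is nonzero. Indeed, by (b) it factors through the top perverse cohomology, which is a sum of pairwise nonisomorphic simple sheaves.

By Verdier duality and [Lys, Corollary 1], the morphism corresponds to a linear form on
$$H_c^{d-d_G}(\mathrm{Bun},\mathcal A^d_W\otimes\mathbb DK_E)\cong H^{2d}\big(X^{(d)},(W\otimes W^*)^{(d)}\big).$$
By its construction in [Lys, §2.7], this form is induced by the trace $(W\otimes W^*)^{(d)}\to\Lambda$, followed by $H^{2d}(X^{(d)},\Lambda)\cong\Lambda$. The trace is split surjective, since its composite with the unit is multiplication by $r^d$. So the form is nonzero. ∎
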